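# Beilinson's Regulator and Formal Fourier-Jacobi Cocycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For orthogonal Shimura varieties over $\mathbb Q$ of odd dimension $n\ge 9$, we show that Beilinson's regulator on $K_2$ maps onto the tempered cuspidal part of Deligne cohomology. The motivic classes are sums of Milnor symbols of Borcherds products on special cycles. The proof rests on a convergence theorem and a rigidity theorem for cocycles of formal Fourier-Jacobi series.

**MSC 2020:** Primary 19F27; Secondary 11F46, 11G18, 14C25

## Introduction

Kudla's modularity conjecture describes the relations among special cycles on an orthogonal Shimura variety. Borcherds [Bo2] derived the relations among divisors from his automorphic products, and Zhang [Zh] carried them to higher codimension. Bruinier and Westerholt-Raum [BR] completed the proof by showing that symmetric formal Fourier-Jacobi series converge. A principal aim of this theory is to supply the motivic classes that zeros of $L$-functions predict. Chow groups belong to the central point. Here we treat the next zero, which belongs to $K_2$.

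Let $V$ be a rational quadratic space of signature $(n,2)$ with $n$ odd, and put $g=(n+3)/2$. Let $X/\mathbb Q$ be the Shimura variety of $\mathrm{SO}(V)$ of some neat level. Classes in
$$H^{n+1}_{\mathcal M}(X,\mathbb Q(g))=\mathrm{CH}^g(X,2)\otimes\mathbb Q$$
are represented by sums $\xi=\sum_i(Z_i,\{\Psi_i,\Psi_i'\})$ whose tame symbols cancel. Here $Z_i$ has codimension $g-2$, and $\Psi_i,\Psi_i'$ are rational functions on it [MS].

Let $\mathcal H$ be the space of harmonic forms of type $(g-1,g-2)$ on $X(\mathbb C)$ that come from everywhere tempered cuspidal representations $\pi$. It is dual to the tempered cuspidal part of $H^{n+1}_{\mathcal D}(X_{\mathbb R},\mathbb R(g))\otimes\mathbb C$. Up to a constant, the regulator of $\xi$ pairs with $\alpha\in\mathcal H$ by
$$r_\alpha(\xi)=\sum_i\int_{Z_i(\mathbb C)}\big(\log|\Psi_i|^2\,\bar\partial\log|\Psi_i'|^2-\log|\Psi_i'|^2\,\bar\partial\log|\Psi_i|^2\big)\wedge\alpha .$$
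See [BCLR] for such pairings on open Shimura varieties. The standard $L$-function of each $\pi$ has a simple zero at $s=-\frac12$. Accordingly, Beilinson [Be] predicts that $r_\alpha\neq0$.

**Theorem (Surjectivity of the Regulator).** *Let $n\ge9$ be odd. For every non-zero $\alpha\in\mathcal H$ there is a class $\xi\in H^{n+1}_{\mathcal M}(X,\mathbb Q(g))$ with $r_\alpha(\xi)\ne0$. It can be taken to be a sum of transfers of symbols of Borcherds products on special cycles.*

There is no assumption on the level, on periods, or on central values.

**Corollary.** *The dimension of $H^{n+1}_{\mathcal M}(X,\mathbb Q(g))$ is at least $\dim\mathcal H$.*

*Remark.* We prove the existence part of Beilinson's conjecture on the open variety $X$. We do not prove his formula for $L'(-\frac12,\pi)$, nor that the classes extend to a proper integral model.

*Remark.* For $n=1$ and $n=3$, classes in these groups were constructed by Beilinson [Be] and Lemma [Le], who also relate them to $L$-values. Both use modular units, which do not exist on the special cycles that occur for larger $n$. The idea of a complex built from Shimura subvarieties is due to Ramakrishnan; see [Sr, §7.2]. Ma [Ma] constructed a complex of Borcherds products that maps to the Gersten complex, and raised the study of its regulators. Our classes are of this kind.

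The proof is by contradiction and has three parts. Suppose that $r_\alpha$ vanishes on all cycles. Then it factors through the tame symbol, and this yields a formal series in genus $g$. Its Fourier-Jacobi coefficients are defined only up to Jacobi forms, and it obeys a cocycle condition in place of the symmetry condition of [BR].

First, we show that such a series can be made convergent. The use of a quantitative Sturm bound follows Pollack [Po]. The new step glues Jacobi forms from their values at torsion points by means of a theta block in the sense of [GSZ]. Second, the cocycle condition holds only on products of modular curves, and we show that it propagates to the Siegel upper half space. Here we use Knopp's averaging of cocycles [Kn] and a standard device from the theory of Mahler equations; compare [SS]. Third, we lift $\alpha$ to a non-zero harmonic $(0,2)$-form on the Siegel modular variety, and use the convergent series to show that this form is exact.

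Section 1 fixes notation. Sections 2 and 3 prove convergence and rigidity. Section 4 attaches a cocycle to a vanishing regulator, and Section 5 derives the contradiction. Section 6 lists open questions.

## 1 | Preliminaries

**§1.1 Formal series.** Let $g\geq2$, and let $e_1,\dots,e_g,f_1,\dots,f_g$ be a symplectic basis of $\mathbb Q^{2g}$. Put $G=\mathrm{Mp}_{2g}(\mathbb Q)$, $\Gamma=\mathrm{Mp}_{2g}(\mathbb Z)$, $\mathbb G=\mathrm{Mp}_{2g}(\mathbb A_f)$, and $\mathbb K=\mathrm{Mp}_{2g}(\hat{\mathbb Z})$. We write $y=\operatorname{Im}\tau$ and $q^T=e^{2\pi i\operatorname{tr}T\tau}$, and $\|x\|$ denotes the height of $x\in\mathbb G$.

Functions $F(\tau,x)$ on $\mathbb H_g\times\mathbb G$ are right invariant under an open subgroup, their level. In weight $k\in\frac12\mathbb Z$ we set
$$(F|\gamma)(\tau,x)=j(\gamma,\tau)^{-2k}F(\gamma\tau,\gamma x)\qquad(\gamma\in G),$$
and we require the kernel of the covering to act trivially.

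Let $P$ and $Q$ be the stabilizers in $G$ of $L_0=\langle e_1,\dots,e_g\rangle$ and $I_0=\langle e_2,\dots,e_g\rangle$. Let $S_i$ be the usual inversion in the plane $\langle e_i,f_i\rangle$, and let $\iota\in P$ exchange the indices $1$ and $2$.

The *index* of $T$ is its lower right block $m$ of size $g-1$. A *formal series* is a $(P\cap Q)$-invariant sum $C=\sum C_T(x)q^T$ over $T\ge0$ of positive definite index. We put $D(T)=\det T/\det m$. We call $C$ a *Jacobi series* if the part of each index is a Jacobi form. We call it *symmetric* if it is $P$-invariant.

By the Iwasawa decomposition, $C$ is determined by its restriction to $\mathbb K$. This is a classical series with coefficients $C_T$ in a unitary congruence representation. Conversely, such a vector valued series extends uniquely to $\mathbb G$. Let $\Lambda_x=\mathbb Q^{2g}\cap x\hat{\mathbb Z}^{2g}$, and write $\Lambda_x\cap L_0=a\mathbb Z^g$ with $aI_0=I_0$. Then
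$$|C_T(x)|\le|\det a|^k\,\|C_{{}^ta\,T a}\|.\tag{1.1}$$

For positive definite $m_0$ of size $g-2$, the part of $C$ with lower right block $m_0$ has a theta decomposition. Its coefficients form a vector valued formal series $C^{m_0}$ of genus $2$ and weight $\kappa=k-\frac{g-2}2$. Its level and dimension are polynomially bounded in $\det m_0$. The index $m$ becomes the number $\det m/\det m_0$, and $D(T)$ is unchanged. For $g=2$ we take $C^{m_0}=C$.

**§1.2 Relations.** Assume $\kappa>\frac52$ and put $K=\lceil\kappa\rceil+1$. For a $q$-series $F$, let $F_{\le t}$ be its part of order at most $t$.

**Lemma 1.1.** *Let $F$ be weakly holomorphic of weight $l$, $|l|\le\kappa$, for a unitary representation of $\mathrm{Mp}_2(\mathbb Z)$ with finite image. The following hold with constants that depend only on $\kappa$.*

1. *On $\frac12\le y\le2$ we have $\sup\|F\|\ll\sup\|F_{\le K}\|$. If $F$ is holomorphic, its $t$-th coefficient is $\ll(1+t)^\kappa\sup\|F_{\le K}\|$.*
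2. *If $l<0$, then $\sup\|F\|\ll\sup\|F_{\le0}\|$ on $\frac12\le y\le Y$, for a fixed $Y\geq2$.*

*Proof.* A point with $y=\frac12$ is equivalent to one with $\frac{\sqrt3}2\le y\le2$, at the cost of a factor $2^{\kappa}$. There the maximum principle bounds $\|F-F_{\le K}\|$ by $e^{-2K}$ times its supremum on $y=\frac12$. Since $2^\kappa e^{-2K}<\frac12$, this term can be absorbed. Hecke's argument then bounds the coefficients.

For $l<0$, the invariant function $\log(y^{l/2}\|F\|)$ is subharmonic. Its maximum on $y=\frac12$ is therefore at most its maximum on $y=Y$. Choose $Y$ with $(2Y)^{l/2}<\frac12$ and absorb $F-F_{\le0}$. ∎

By [Bo2, Theorem 3.1], a finite combination of coefficient functionals that kills all holomorphic forms of a given weight and type is the pairing with a weakly holomorphic form $f$ of dual weight and type. For a convergent periodic series $F$, Cauchy's theorem gives
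$$\mathrm{CT}\langle f,F\rangle=\tfrac12\int_{\mathrm{arc}}\langle f,F-F|S\rangle\,d\tau ,\tag{1.2}$$
where the arc is the lower boundary of the standard fundamental domain.

Adelically, a *relation* is a finite sum $F\mapsto\sum_{t\geq 0}\int f_t(x)F_t(x)\,dx$, with $f_t\in C_c^\infty(\mathrm{Mp}_2(\mathbb A_f))$, that kills all holomorphic modular forms of weight $\kappa$. Consider a series in $q_1,q_2$ on $\mathrm{Mp}_4(\mathbb A_f)$ that is invariant under the Borel subgroups of both planes. We call it *partially modular* if, for every $x$, its restriction to $\mathrm{Mp}_2(\mathbb A_f)^2x$ is killed by all tensor products of two relations.

**Lemma 1.2.** *A convergent series $F$ of this kind is partially modular if and only if $F|(1-S_1)(1-S_2)=0$.*

*Proof.* Spaces of modular forms of fixed level are finite dimensional. So on $\mathrm{Mp}_2(\hat{\mathbb Z})^2x$, a partially modular $F$ is the sum of a convergent series modular in $\tau_1$ and one modular in $\tau_2$. For the converse, apply (1.2) twice. ∎

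For $N_i\ge1$, let $\Lambda_i=\mathbb Ze_i+\mathbb ZN_if_i$, with stabilizer $\mathbb K_i\subset\mathrm{Mp}_2(\mathbb A_f)$. Apply Lemma 1.1 in the variable $N_i\tau_i$. For each $t$ and each level we obtain a relation of the form
$$F\longmapsto F_t(1)-\sum_{t'\le KN_i}\int_{\mathbb K_i}f_{t'}F_{t'},\tag{1.3}$$
with $f_{t'}$ polynomially bounded in $t$, $N_i$, and the level.

**§1.3 Octagons.** Consider the graph whose vertices are the rational isotropic subspaces of dimensions $g-1$ and $g$, with an edge from $I$ to $L$ if $I\subset L$. The subspaces generated by $\langle e_3,\dots,e_g\rangle$ and subsets of $\{e_1,f_1,e_2,f_2\}$ form a cycle $a_0$ of length eight. Its $G$-translates are called *octagons*.

The octagons span all cycles. Indeed, the part of the building in dimensions at least $g-2$ is simply connected for $g\geq3$ [Bj], and the Solomon-Tits theorem applies to its links.

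A $(P\cap Q)$-invariant function $w$ on $\mathbb H_g\times\mathbb G$ defines an equivariant cochain on this graph. Its value on $a_0$ is
$$\textstyle\oint w=(w-w|\iota)\,|\,(1-S_1)(1-S_2).$$

## 2 | Convergence of Formal Fourier-Jacobi Cocycles

**§2.1 The statement.** Let $R=(R^{m_0})$ be a family of series in $q_1,q_2$ on $\mathrm{Mp}_4(\mathbb A_f)$. Assume that their coefficients are polynomially bounded in the exponents, in $\|x\|$, and in $\det m_0$. A formal series $C$ is a *cocycle modulo $R$* if every
$$(C^{m_0}-C^{m_0}|\iota)\big(\operatorname{diag}(\tau_1,\tau_2),x\big)-R^{m_0}(\tau_1,\tau_2,x)\tag{2.1}$$
is partially modular. For $R=0$ we speak of a *cocycle*.

**Theorem 2.1.** *A cocycle modulo $R$ is the sum of a Jacobi series, a symmetric series, and a series $C'$ with*
$$\|C'_T\|\ll\exp\big(c\log^3(2+\det m)\big).$$
*In particular, $C'$ converges on $\mathbb H_g$.*

*For $g=2$, the cocycles of level $\mathbb K'\subset\mathbb K$, taken modulo Jacobi series and symmetric series, form a space of dimension $\ll_\kappa[\mathbb K:\mathbb K']$.*

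**§2.2 Gluing Jacobi forms.** Choose $\ell\ge100$ and distinct primes $\ell_1,\dots,\ell_{20K}$ in $[0.98\,\ell,\ell]$. With $\vartheta$ the odd Jacobi theta function, put
$$\psi(\tau,z)=\vartheta(\tau,z)^{1-20K}\prod_i\vartheta(\tau,\ell_iz).$$
This function has weight $\frac12$ and an index $M$ with $M-2\ge9.4K\ell^2$. Its zeros are simple and form the union $Z$ of the $\ell_i$-torsion subgroups, so $\#Z=2M$.

Let $\phi=\sum_jh_j(\tau)\theta_j(\tau,z)$ be a formal series of weight $\kappa$ and rational index $\mu\in[M-2,M-1]$. Its type $\sigma$ is a unitary representation of the integral Jacobi group with finite image. Only the periodicity and the elliptic law are assumed. Write $Eh$ for the family of normalized values of $\phi$ at the points of $Z$.

**Lemma 2.2.** *Suppose that the coefficients of $Eh$ of order at most $8K$ lie within $B$ of those of a modular form $F$. Then the coefficients of $h$ of order at most $2K$ lie within $O((\dim\sigma)^cB)$ of the theta coefficients of a Jacobi form.*

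*Proof.* We first construct a left inverse $\Pi(\tau)$ of $E(\tau)$. Let $e(\beta)$ be the multiplier of $\phi/\psi$ under $z\mapsto z+1$, where $\beta$ has eigenvalues in $[0,1)$. Given values $F(z_0)$ on the zeros of $\psi$ that obey the elliptic law, put
$$u_F(z)=2\pi i\sum_{z_0\bmod\mathbb Z}\frac{e(\beta(z-z_0))}{e(z-z_0)-1}\,\frac{F(z_0)}{\psi'(z_0)} .$$
The sum converges because $\mu<M$. If the $F(z_0)$ are the values of a theta function, then $\psi u_F$ is that function, by Liouville's theorem. We read off $\Pi F$ from the coefficients of $e(rz)$ in $\psi u_F$ with $-\mu<r\le\mu$. By averaging, we make $\Pi$ equivariant for $\tau\mapsto\tau+1$.

In the invariant norm, $\vartheta$ is bounded. Away from its zeros it is $\gg|q|^{1/8}$, as is $\vartheta'(0)$. Hence $\psi$ and $1/\psi'(z_0)$ are $\ll|q|^{-5K/2}$. Computing the $r$-th coefficient on the line $\operatorname{Im}z=-ry/2\mu$ gives
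$$\|\Pi\|\ll|q|^{-5K-(M-\mu)/4}\le|q|^{-5K-1/2},$$
uniformly in $\sigma$ and $\mu$.

Let $E'$ be the evaluation map for index $M-\mu$ and the complementary type, and set $\operatorname{Res}F={}^tE'(F/\psi')$. The residue theorem and a dimension count give $\ker\operatorname{Res}=\operatorname{im}E$. By the construction above, $E'$ also has a uniformly bounded left inverse on the arc. So on the arc,
$$\operatorname{dist}(F,\operatorname{im}E)\ll\|\operatorname{Res}F\| .$$

Write $F=Eh+\varepsilon+O(q^{>8K})$, where $\varepsilon$ has order at most $8K$ and coefficients bounded by $B$. From now on we suppress powers of $\dim\sigma$. The form $\operatorname{Res}F$ is weakly holomorphic of weight $\kappa-1$, and it agrees with $\operatorname{Res}\varepsilon$ up to order $K$. By Lemma 1.1 it is $O(B)$ on the arc. Since $\Pi-\Pi|S$ kills $\operatorname{im}E$, we get $\Pi F-(\Pi F)|S=O(B)$ there.

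Now let $f$ be weakly holomorphic, dual to $h$, with pole order at most $2K$ and $\|f_{\le0}\|\le1$. Its weight $\frac52-\kappa$ is negative, so Lemma 1.1 bounds $f$. We have
$$\mathrm{CT}\langle f,h\rangle=\mathrm{CT}\langle f,\Pi F\rangle-\mathrm{CT}\langle f,\Pi\varepsilon\rangle,$$
and this is $O(B)$ by (1.2). The lemma follows by duality. ∎

**§2.3 Estimates in genus two.** Call a Fourier-Jacobi coefficient *normalized* if its theta coefficients of order at most $2K$ are orthogonal to those of all Jacobi forms. Fix $m_1\ge2K$ so large that every real number $\ge m_1$ has the form $d^2\mu$ with $d\in\mathbb N$ and $\mu\in[M-2,M-1]$. Then fix $\lambda$ sufficiently large. Both constants depend only on $\kappa$.

In the next lemma $C$ stands for $C^{m_0}$, and $T=(t,r,m)$ is the exponent of $q_1^te(rz)q_2^m$. The numbers $m$, $\det m_0$, and the level are polynomially bounded in a parameter $\Delta\ge2$. Put $\epsilon_R=0$ if $R=0$, and $\epsilon_R=1$ otherwise.

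**Lemma 2.3.** *Assume that all coefficients of $C$ of index at least $\lambda/2$ are normalized. Let $m\ge\lambda$, and let $B\ge\epsilon_R$ bound all $\|C_T\|$ of index at most $0.9m$. Then the following are at most $\exp(c\log^2\Delta)B$:*

1. *$\|C_T\|$, for $T$ of index $m$ with $D(T)\le Km/m_1$;*
2. *$\|C_T-(C|\iota)_T\|$, for $T=(t,r,m)$ with $t\le m$.*

*Proof.* Let $n(\nu)$ be the translation $z\mapsto z+\nu$. We use the following consequence of (1.1). If $\Lambda_x\supset b\Lambda_i$, then $\Lambda_{x'}$ contains $be_i$ for all $x'\in\mathbb K_1\mathbb K_2x$. So the terms of $C|\iota$ (for $i=1$) or of $C$ (for $i=2$) with exponent $t_i$ involve only indices at most $b^2t_i$.

(1) We prove this for all $m\geq0.9\lambda$. Let $1\le N\le m/m_1$, put $N_1=N$, and write $m/N=d^2\mu$. Let $\mathbb J$ be the subgroup of the adelic Jacobi group generated by $\mathbb K_1$ and the Heisenberg translations in $d^{-1}\hat\Lambda_1$. Restrict the coefficient of index $m$ to $\mathbb J$. In the variables $(N\tau_1,Ndz)$ this is a series $\phi$ as in §2.2.

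Every vector in $\hat\Lambda_1$ is $\mathbb K_1$-equivalent to a multiple of $e_1$. So the values of $\phi$ at the $\ell_i$-torsion points are, up to roots of unity, the values at $z=0$ on cosets $\mathbb K_1x$, where
$$x\in n(\nu)\mathbb K_1,\qquad \ell_idN\nu\in\mathbb Z .$$
Put $N_2=\ell_idN$. Then $\Lambda_x$ contains $\Lambda_2$ and $\ell_id\Lambda_1$.

Apply the relation (1.3) with $t=m$ to (2.1) in the variable $\tau_2$. The result is modular in $\tau_1$. For $t_1\le8KN$, it differs from the values of $\phi$ by three kinds of terms:

- terms of $R$;
- terms of $C$ of index at most $KN_2\le0.9m$;
- terms of $C|\iota$ of index at most $8KN\ell^2d^2=8K\ell^2m/\mu\le0.9m$.

By Lemma 2.2 there is a Jacobi form $\phi_N$ that agrees with $\phi$ for $D\le2KN$, up to $O(\Delta^cB)$.

For $N=1$, the value of $\phi_1$ at the identity is a Jacobi form of the original type. Normalization therefore bounds the coefficients with $D\le2K$.

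Suppose that those with $D\le KN$ have been bounded. For $x\in\mathbb J$, the vector $e_2$ is primitive in $\Lambda_x$, and the image of $\Lambda_x\cap L_0$ modulo $e_2$ contains $e_1$. By (1.1), the coefficients of $\phi$ with $D\le KN$ are then bounded on all of $\mathbb J$. The same follows for $\phi_N$, and Lemma 1.1 extends the bound to $D\le2KN$. Taking $N=1,2,4,\dots$ requires $O(\log m)$ steps, each of which costs a factor $\Delta^c$.

(2) Let $N\in[m/4m_1,m/2m_1]$ be prime. Take $N_1=N_2=N$ and $x=n(\nu)$ with $N\nu\in\mathbb Z$. Apply (1.3) in both variables to (2.1). This expresses
$$\sum_r(C-C|\iota)_{(t,r,m)}\,e(r\nu)$$
through $R$ and through terms in which one exponent is at most $KN$. Each of the latter either has index at most $0.9m$, or is covered by (1) for the index $m$ or $t$.

On an eigenspace of $n(1)$, this sum is a polynomial in $e(\nu)$ of degree at most $4m$, up to a monomial. Using $20m_1$ primes $N$, we bound it at more than $4m$ roots of unity. These are the zeros of $(\zeta-1)\prod_N\frac{\zeta^N-1}{\zeta-1}$. As the number of factors is bounded, Lagrange interpolation loses only a power of $m$. ∎

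**§2.4 Proof of Theorem 2.1.** Each primitive sublattice $W\subset\mathbb Z^g$ of rank $g-1$ determines a coset of $P\cap Q\cap\Gamma$ in $P\cap\Gamma$. Let $C_{T,W}$ be the $T$-th coefficient of the corresponding translate of $C$. We call $\det(T|_W)$ its *height*. For an index $m$, let $\lambda(m)$ be the maximum of $\det m/\det m_0$ over the restrictions $m_0$ to primitive sublattices of corank one.

We modify $C$ by induction on the height $\Delta$, in two steps.

- Subtract Jacobi forms so that all coefficients with $\det m=\Delta$ and $\lambda(m)\ge\lambda/2$ become normalized.
- For each $T>0$ of minimal height $\Delta$, subtract the mean of the $C_{T,W}$ over the $W$ of minimal height. These means form a symmetric series.

If $W$ has minimal height, Hermite's argument in the dual lattice gives $\lambda(m)\le\frac43D(T)$. So the second step does not disturb the first. Call the result $C'$. It depends linearly on $C$ and is again a cocycle modulo $R$.

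Let $A(\Delta)$ be the supremum of the norms of its coefficients of height at most $\Delta$. Put $B(\Delta)=\exp(c\log^2(2+\Delta))(\epsilon_R+A(0.9\Delta))$. Consider a coefficient $C'_{T,W}$ of height $\Delta$ and index $m$, and put $D=\det T/\Delta$.

*Case $D<\lambda$.* If $\lambda(m)\ge\lambda m_1$, Lemma 2.3(1) bounds the coefficient by $B(\Delta)$. Otherwise $\det m$ is bounded. This leaves finitely many coefficients up to equivalence. Let $A_0$ bound these exceptional ones.

*Case $D\ge\lambda$.* Suppose that $W'\ne W$ has height at most $\Delta$, and put $m_0=T|_{W\cap W'}$. Let $\bar m=\Delta/\det m_0$. The binary Schur complement has determinant $\bar mD$ and two independent vectors of norm at most $\bar m$. Hence $\bar m\ge D\ge\lambda$.

If $W$ is not minimal, choose $W'$ of smaller height. By Gauss reduction we may assume that $W$ and $W'$ give a basis of the binary lattice. Lemma 2.3(2) then bounds $C'_{T,W}-C'_{T,W'}$ by $B(\Delta)$. If $W$ is minimal, the same bound holds for every other minimal $W'$, because two independent minimal vectors of a binary lattice form a basis. In this case the mean vanishes, so $\|C'_{T,W}\|\le B(\Delta)$.

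Let $\Delta^-$ be the height preceding $\Delta$. We have shown
$$A(\Delta)\le A_0+A(\Delta^-)+B(\Delta).$$
There are $O(\Delta)$ heights below $\Delta$, so iteration gives the stated growth.

If $g=2$, $R=0$, and $A_0=0$, the same inequality gives $C'=0$. The exceptional $T$ can be chosen in a bounded region that depends only on $\kappa$. Each eigenvector of the integral translations contributes $O_\kappa(1)$ of them. This proves the dimension bound. ∎

## 3 | Rigidity of Convergent Cocycles

In this section $g=2$, and $z$ is the off-diagonal entry of $\tau$. By a *symbol* we mean a $G$-equivariant linear map defined on the cycles of the graph in §1.3. We show that a symbol is zero if its value on $a_0$ vanishes at $z=0$.

**§3.1 Equivariant bundles.**

**Lemma 3.1.** *Let $\mathcal E$ be a $G$-equivariant holomorphic vector bundle on $\mathbb H_2$. Assume that it is generated by the space $\mathcal R$ of sections fixed by some congruence subgroup. Then the action extends continuously to $\mathrm{Mp}_4(\mathbb R)$.*

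*Proof.* Take a generic basis $s_1,\dots,s_r\in\mathcal R$, with determinant $\Omega$. The divisor of $\Omega$ is algebraic, by the Remmert-Stein theorem on the Satake compactification. Choose a modular form $\Theta\neq0$ whose divisor contains it. By the Koecher principle, $\Theta\Omega'/\Omega$ is a modular form for every $\Omega'\in\bigwedge^r\mathcal R$.

Let $\Lambda$ be a lattice of translations fixing $\Theta$ and the $s_i$. Fix $y_0>0$ such that $v(T)=\operatorname{tr}Ty_0$ is injective on rational $T$. We use $v$ as a valuation on Fourier series.

Let $N$ be large and prime to $2N_0$, where $N_0=4^{r!}-1$. The constants $c,\epsilon>0$ below do not depend on $N$. Decompose the $s_i$ into eigenvectors of $N^{-1}\Lambda$. By multilinearity there are components $s_i'$, with characters $\chi_i\in\Lambda^\vee/N\Lambda^\vee$, whose determinant satisfies $-v(\Theta)\le v(\Omega'/\Omega)\le0$.

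Only finitely many leading exponents are possible for $\Theta\Omega'/\Omega$. Hence, for every $\Lambda$-invariant $\Omega''\in\bigwedge^r\mathcal R$, the quotient $\Omega''/\Omega'$ has a Fourier expansion with exponents satisfying
$$v(T)\ge\epsilon|T|-c.\tag{3.1}$$
It converges for large $y$ in a cone around $y_0$.

Let $\delta$ be pullback by $\tau\mapsto4\tau$, and write $\delta s'=s'A$. The exponents of $A_{ij}$ satisfy (3.1) and are congruent to $4\chi_j-\chi_i$. Also $v(\det A)\le c$. So for some permutation $p$, all the classes $4\chi_j-\chi_{p(j)}$ have bounded representatives $D_j$.

Solve $4T_j-T_{p(j)}=D_j$. Then the $T_j$ are bounded, and $N_0(\chi_j-T_j)\in N\Lambda^\vee$. Thus $s_j''=q^{-T_j}s_j'$ is invariant under $(N_0/N)\Lambda$.

The matrix $A''$ of $\delta$ in this basis has exponents in $(N/N_0)\Lambda^\vee$ that satisfy (3.1), and $v(\det A'')\le c$. For large $N$ this forces $A''=A_0+O(e^{-\epsilon|y|})$ on a smaller cone, with $A_0$ constant and invertible. Therefore
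$$\lim_{i\to\infty}(\delta^is'')A_0^{-i}$$
exists on the tube over this cone. It is a holomorphic frame, invariant under the dense group $N_0\Lambda[\frac12]$.

The sections on the tube that are invariant under some multiple of $\Lambda[\frac12]$ are the constant combinations of this frame. The rational translations act on them by finitely many torsion characters. This set of characters is stable under scaling by all squares, so they are trivial. Hence the action of the translations extends continuously to real ones on this tube. By $\mathrm{GL}_2(\mathbb Q)$-equivariance, it does so everywhere.

Finally, a general element of $\mathrm{Sp}_4$ is a product of inversions and of translations that depend rationally on it. So the whole action extends. ∎

**§3.2 Symbols without adelic variable.**

**Lemma 3.2.** *Let $h$ be a symbol with values in holomorphic functions on $\mathbb H_2$ of an irreducible, possibly half-integral, vector valued weight. If $f=h(a_0)$ vanishes at $z=0$, then $h=0$.*

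*Proof.* Suppose that $f=z^ef_e(\tau_1,\tau_2)+O(z^{e+1})$ with $e\ge1$ and $f_e\ne0$. Consider a non-zero weight component of $f_e$, and let $l$ be its weight in $\tau_1$. Invariance under the diagonal torus makes it proportional to $\tau_1^{-l/2}$.

Replace the cusps $\infty,0$ of the first plane by $c,c'$. By additivity, the component becomes $(\tau_1-c')^{-l/2}-(\tau_1-c)^{-l/2}$. By equivariance, it is proportional to
$$|c-c'|^{l/2}\big((\tau_1-c)(\tau_1-c')\big)^{-l/2}.$$
Letting $c'\to c$ gives $l=2$. The same holds in $\tau_2$. So the weight restricts to some $\mathrm{Sym}^{2b}$ on $\mathrm{SL}_2$, and $f_e(i,i)$ is a non-zero multiple of the zero weight vector $(XY)^b$.

Now consider the octagons through $L_0$ and $\langle f_1,f_2\rangle$. They are differences of paths indexed by the lines in $L_0$. Their values at $\tau=i1_2$ extend by continuity to real lines. They have the form $p(\theta)-p(\theta')$ in the angles of the two lines.

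The derivative $p'$ is $\mathrm{SO}(2)$-equivariant, and the hypothesis says that $p$ has period $\pi/2$. So $p^{(e)}(0)$ has only $\mathrm{SO}(2)$-weights in $4\mathbb Z\setminus\{0\}$. This vector is a non-zero multiple of $f_e(i,i)$. But $(XY)^b$ has a component of weight $0$ if $b$ is even, and one of weight $2$ if $b$ is odd. This is a contradiction. ∎

**§3.3 The rigidity theorem.**

**Theorem 3.3.** *Let $h$ be a symbol with values in holomorphic functions on $\mathbb H_2\times\mathbb G$. Assume that it is the sum of a symbol $h_1$ of polynomial growth in $(\tau,x)$ and the symbol of a convergent formal series. If $h(a_0)$ vanishes at $z=0$ for all $x$, then $h=0$.*

*Proof.* We first remove $h_1$. For opposite edges $e,e'$, let $[e,e']$ be the octagon through both, oriented along $e$. For other pairs let it be zero. For fixed $e'$, every cycle $\sum n_ee$ equals $\sum n_e[e,e']$.

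Let $e_0=(I_0,L_0)$. Choose $\tau_0$ and a large even $l$ so that the Poincaré series $\theta=\sum_{\gamma\in\Gamma}p|_l\gamma$ of $p=\det(\tau-\bar\tau_0)^{-l}$ is non-zero. For $x\in\mathbb K$ put
$$C_1=\sum_{\gamma\in\Gamma}(p|_l\gamma)\,h_1([e_0,\gamma^{-1}e_0]).$$
For large $l$ this converges and has polynomial growth, so its exponents are semi-definite. Its symbol is $\theta h_1$. Since $\theta$ is a cusp form, $\theta C_1$ is a convergent formal series.

Thus it suffices to prove $\mathcal M_\kappa=0$ for large $\kappa$. Here $\mathcal M_\kappa$ is the space of those $\oint C$, with $C$ convergent of weight $\kappa$, that vanish at $z=0$.

By Lemma 1.2, such a $C$ is a cocycle. Suppose that it is formally the sum of a Jacobi series and a symmetric series. The differential operators of [EZ, §3] and [Ib] map weight $\kappa$ equivariantly to weight $(\kappa+i,\kappa+i)$ on $z=0$, and together they determine all jets along $z=0$. They send $C-C|\iota$ to partially modular series. So $\oint C=0$ by Lemma 1.2. Theorem 2.1 now gives
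$$\dim\mathcal M_\kappa^{\mathbb K'}\ll_\kappa[\mathbb K:\mathbb K'].\tag{3.2}$$

Let $\mathcal E_\tau$ be the quotient of $\mathcal M_\kappa$ by the common kernel of the functionals $h\mapsto h(a)(\tau,1)$, where $a$ runs through all cycles. Elements that are independent in $\mathcal E_\tau$ are independent over the ring of modular forms. For a fixed large weight $l$, the modular forms of principal level $\mathbb K'$ have dimension $\gg[\mathbb K:\mathbb K']$. So (3.2) in weight $\kappa+l$ bounds $\dim\mathcal E_\tau$.

Right translation by $\gamma\in G$ identifies $\mathcal E_\tau$ with $\mathcal E_{\gamma\tau}$. The locus where the dimension drops is a $G$-stable proper analytic set, hence empty. So the $\mathcal E_\tau$ form a vector bundle as in Lemma 3.1, and this bundle is homogeneous.

The functionals above define a symbol with values in sections of $\mathcal E^\vee$, twisted by weight $\kappa$. They generate this bundle. If $\mathcal E\ne0$, projection to an irreducible homogeneous quotient contradicts Lemma 3.2. Hence $\mathcal E=0$, and so $\mathcal M_\kappa=0$. ∎

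## 4 | Symbols of Borcherds Products

From now on $n=2g-3$ with $g\ge6$. We put $k=g-\frac12$, so that $\kappa=\frac{g+1}2$.

**§4.1 A choice of signs.** Assume that the Theorem fails. The forms $\alpha$ for which it fails make up a Hecke module, compatibly with change of level. So we may take $\alpha$ in an irreducible $\pi$, and vary its finite component freely.

We extend $\pi$ to $H=\mathrm O(V)=\mathrm{SO}(V)\times\{\pm1\}$ by local signs with product one. This replaces $X$ by a disjoint union of copies of it, and multiplies $\alpha$ by a sign on each copy.

By the conservation relation [SZ], the first occurrences of the two local extensions in the tower $\mathrm{Mp}_{2r}$ satisfy $r+r'=2g-1$. For an unramified tempered $\pi_p$, the spherical extension has $r=g-1$, since lifts from smaller groups are not tempered. So both extensions occur in genus $g$.

Fix two odd unramified primes $p,p'$. Take the sign $+1$ at infinity and $-1$ at $p$. At the other primes except $p'$, take a sign that occurs in genus $g$, the spherical one almost everywhere. Adjust the product at $p'$.

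We may now assume that $\alpha$ transforms by $\det$ under $\mathrm O(\mathcal L_p)$, for a unimodular lattice $\mathcal L_p$. We shall use the following fact.

(∗) *Any $g-1$ vectors of $V_p$ are fixed by a reflection in $\mathrm O(\mathcal L_p)$.*

Indeed, their orthogonal complement in $\mathcal L_p$ is primitive of rank at least $g>\frac12\dim V$. So it contains a vector of unit norm.

Fix $\varphi\in\mathcal S(V_f^g)$ of the same level as $\alpha$ and of type $\det$ at $p$. By (∗), all its translates $\omega(x)\varphi$ under the Weil representation vanish on linearly dependent tuples.

**§4.2 Constants.** Let $U$ be the orthogonal complement of a positive subspace of dimension $g-1$ or $g-2$. Let $X_U$ be the tower of Shimura varieties of $\mathrm O(U)$, and put $\mathcal F_U=\mathbb Q(X_U)^\times\otimes\mathbb C$.

The elements of $\mathcal F_U$ without divisor are locally constant. The group $\mathrm O(U_f)$ acts on them by quadratic characters $\chi$ that factor through the determinant and the spinor norm. The invariants are $\mathbb Q^\times\otimes\mathbb C$. Call a module *small* if it is a subquotient of a sum of copies of $\mathcal S(U_f)$.

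**Lemma 4.1.** *No $\chi\ne1$ is a subquotient of a small module. If $\dim U\ge7$, every smooth extension of a small module by a $\chi$-isotypic module splits.*

*Proof.* Choose a prime $\ell$ with $\chi_\ell\ne1$. On the reflection in $v$, this character equals $\pm\beta(Q(v))$ for a quadratic character $\beta$. There is an anisotropic plane all of whose reflections have $\chi_\ell=-1$. If $\beta=1$, any anisotropic plane will do. Otherwise take a suitable multiple of the norm form attached to $\beta$. The plane embeds in $U_\ell$ because $\dim U\ge5$.

Its orthogonal group $O_0$ is compact, and every vector of $U_\ell$ is fixed by a reflection in $O_0$. So the $\chi$-projector of $O_0$ kills small modules. This proves the first claim.

On an extension, this projector is a retraction onto the submodule. It agrees with the $\chi$-projector of any compact open subgroup containing $O_0$. It is therefore equivariant for such a subgroup, and also for the centralizer of $O_0$. If $\dim U\geq7$, the complement of the plane is isotropic. By the theorem of Tits on non-compact open subgroups [Pr], these groups generate $\mathrm O(U_f)$. ∎

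Let $\mathcal B_U\subset\mathcal F_U$ be the largest submodule that has no subquotient $\chi\ne1$. Its elements are determined by their divisors up to $\mathbb Q^\times\otimes\mathbb C$.

**§4.3 Green functions.** Let $\mathbb D$ be the domain of oriented negative planes in $V_{\mathbb R}$. A vector $v$ defines a section $s_v$ of the dual tautological bundle, with $|s_v|^2=-2Q(v^-)$. Here $v^-$ is the projection of $v$ to the plane.

Let $\dim U=g+1$. Let $\mathcal S^0\subset\mathcal S(U_f)$ consist of the functions all of whose $\mathrm{Mp}_2$-translates vanish at $0$. For $\phi\in\mathcal S^0$, Kudla's Green functions [Ku] form the series
$$\mathcal G(\tau,x;\phi)=\sum_{v\in U}(\omega(x)\phi)(h^{-1}v)\,q^{Q(v)}\int_1^\infty e^{-2\pi ty|s_v|^2}\frac{dt}t .$$

The derivative $\bar\partial_\tau\mathcal G$ is a multiple of the Siegel theta function. It is an invariant $(0,1)$-form of weight $\kappa$, and it is bounded because $\phi\in\mathcal S^0$. The invariant Cauchy kernel of weight $\kappa>2$ is integrable on $\mathbb H_1$. Convolution with it gives a bounded invariant primitive $\mathcal G^\flat$. The difference is holomorphic in $\tau$ and decays at infinity, so
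$$\mathcal G^+=\mathcal G-\mathcal G^\flat=\sum_{t>0}\mathcal G_t\,q^t .$$
A similar decomposition appears in [ES].

Let $f$ be a relation. Applied to $\omega(x)\phi$, it gives the principal part of a weakly holomorphic form for the Weil representation, whose constant term vanishes at $0$. By Stokes' theorem, $f(\mathcal G^+)$ is the regularized theta lift of this form. By [Bo1, Theorem 13.3] and [McG] it equals $-\log|\Psi|^2$, up to a locally constant function. Here $\Psi=\Psi(f,\phi)$ is a complex combination of Borcherds products of weight zero.

The divisor of $\Psi$ is defined over $\mathbb Q$, so we may take $\Psi\in\mathcal F_U$. As $f$ and $\phi$ vary, these divisors span a small module. By Lemma 4.1 we can choose all the $\Psi(f,\phi)$ in an extension $\mathcal P_U$ of this module by $\mathbb Q^\times\otimes\mathbb C$.

Consider the tame symbol of two elements of $\mathcal P_U$ along a special divisor $X_{U'}$. It is the restriction of an element of $\mathcal P_U$ of order zero. Restriction is $\mathrm O(U'_f)$-equivariant, and small modules for $U$ are small for $U'$. So this tame symbol lies in $\mathcal B_{U'}$.

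**§4.4 The cocycle.** By assumption, $r_\alpha$ vanishes on those sums of transfers of Borcherds symbols that lie in the kernel of the tame symbol $\partial$. So on all such sums we have $r_\alpha=c\circ\partial$, for a linear functional $c$ on $\bigoplus_Y\mathbb Q(Y)^\times\otimes\mathbb C$. Here $Y$ runs through the subvarieties of codimension $g-1$.

By averaging, we may assume that $c$ has type $\det$ under $\mathrm O(\mathcal L_p)$. By (∗), it then kills the rational constants on the image of each $X_{U'}$. Hence on norms of elements of the $\mathcal B_{U'}$, the value of $c$ depends only on the divisor. Extend it to a functional $c'$ on the divisors of the normalizations of the special cycles of codimension $g-1$.

Kudla's cycle $Z(T,\varphi)$ for $T>0$ is a weighted sum over tuples $(v_1,\dots,v_g)$. By remembering the span of $v_2,\dots,v_g$, we lift it to a divisor $\tilde Z(T,\varphi)$ on these normalizations. Put
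$$C=\sum_{T>0}c'\big(\tilde Z(T,\omega(x)\varphi)\big)\,q^T .$$
This is a formal series of weight $k$.

Now fix $v_3,\dots,v_g$ with Gram matrix $m_0>0$ and orthogonal complement $U$. Also fix the projections of $v_1,v_2$ to $U^\perp$, which index the theta components. Then $\omega(x)\varphi$ restricts to an element $\sum\phi_1\otimes\phi_2$ of $\mathcal S^0\otimes\mathcal S^0$, because its translates vanish on dependent pairs. Put $\mathcal G_i^+=\mathcal G^+(\tau_i;\phi_i)$. Summing over the terms $\phi_1\otimes\phi_2$ and over the components of the cycle of index $m_0$, we define
$$R^{m_0}=\sum\int_{X_U}\big(\mathcal G_1^+\,\bar\partial\mathcal G_2^+-\mathcal G_2^+\,\bar\partial\mathcal G_1^+\big)\wedge\alpha .\tag{4.1}$$
Integrals at deeper level are divided by the degree of the covering.

**Proposition 4.2.** *The family $R$ is polynomially bounded, and $C$ is a cocycle modulo $R$.*

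*Proof.* Apply relations $f_1,f_2$ to (4.1). This gives $r_\alpha$ of $\sum\{\Psi(f_1,\phi_1),\Psi(f_2,\phi_2)\}$. The tame symbol of this sum lies in the $\mathcal B_{U'}$, so $c$ may be computed from its divisor.

Special divisors of independent vectors meet transversally. The divisor of the tame symbol therefore counts each pair $(v_1,v_2)$ once on the cycle of $v_2$, and once with the opposite sign on the cycle of $v_1$. Its image under $c'$ is $(f_1\otimes f_2)(C^{m_0}-C^{m_0}|\iota)$. This proves the cocycle condition.

For the bound, take $m_0$ reduced, and cover Siegel sets for $X$ by balls of radius one. On each ball, the number of relevant tuples $(v_3,\dots,v_g)$ is polynomial in $\det m_0$ and in the height of the ball. So are the levels of the $\phi_i$, up to a power of $\|x\|$.

Compute $\mathcal G_t$ from $\mathcal G-\mathcal G^\flat$ at $y=1/t$. A non-zero $s_v$ never vanishes to second order. So the $L^3$-norm of $\mathcal G_t$ and the $L^{3/2}$-norm of its gradient are polynomially bounded on each ball. Hölder's inequality and the rapid decay of $\alpha$ finish the proof. ∎

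## 5 | Non-Vanishing of the Regulator

**§5.1 A harmonic theta lift.** For $v\in V_{\mathbb R}^g$, put $s_i=s_{v_i}$ and $\xi_i=\nabla s_i$. Let $\xi^{(i)}$ and $\xi^{(ij)}$ be the signed contractions of $\xi_1\wedge\dots\wedge\xi_g$ that omit the indicated factors. For symmetric matrices $a,b$ set
$$\eta^0_v(a,b)=e^{-2\pi\sum|s_i|^2}\sum_{i,j,i',j'}(a_{ii'}b_{jj'}-b_{ii'}a_{jj'})\,s_{j'}\,\xi^{(ij)}\wedge\bar\xi^{(i')} .$$
This is a $(g-2,g-1)$-form on $\mathbb D$. We define a $2$-form on the cone of positive matrices $y$ by
$$\eta_T(y)(a,b)=\int_X\sum_{Q(v)=T}(\omega(x)\varphi)(h^{-1}v)\,\eta^0_{vy^{1/2}}\big(y^{-1/2}ay^{-1/2},y^{-1/2}by^{-1/2}\big)\wedge\alpha .$$
Let $\eta=\sum_Tq^T\eta_T(y)$, where $dy$ is replaced by its $(0,1)$-part.

**Proposition 5.1.** *The form $\eta$ is a $G$-invariant cuspidal $(0,2)$-form of weight $k$, with $\bar\partial\eta=\bar\partial^*\eta=0$. For suitable $\varphi$ and a suitable finite component of $\alpha$, it is non-zero.*

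*Proof.* The representation $\pi_\infty$ is a discrete series. The form $\alpha$ lies in its lowest $\mathrm O(n)\times\mathrm O(2)$-type, $\varrho=(2^{g-2},1)\boxtimes\mathrm{std}$.

As $\alpha$ is primitive, the polynomial factor of $\eta^0_v\wedge\alpha$ is pluriharmonic. Our formula extracts the joint harmonics attached to $\varrho$. Their $\mathrm U(g)$-type is
$$\tfrac{n-2}2+(2,\dots,2,1,-1)=k+(0,\dots,0,-1,-3),$$
which is the type of $(0,2)$-forms of weight $k$. So $\eta$ is an invariant form in the theta lift of $\pi$.

It is cuspidal because the translates of $\varphi$ vanish on dependent tuples. Its infinitesimal character is $(k-1,\dots,k-g)$. By Kuga's lemma it is harmonic.

For the non-vanishing we use [GQT, Theorem 1.3]. It states that a lift in this range, from an orthogonal group to a metaplectic group, is non-zero under three conditions: all lower lifts vanish, all local lifts are non-zero, and $L(\frac32,\pi)\ne0$. The lower lifts vanish at $p$. The $L$-value is non-zero because $\pi$ is tempered. The finite local lifts were arranged in §4.1.

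It remains to treat infinity. By [VZ], the highest weight $(a_1,\dots,a_{g-2};b)$ of any type in $\pi_\infty$ satisfies $\sum a_i+|b|\ge2g-3$. So the type has degree at least $2g-3$ in the Fock model. The parity of the degree is given by the sign of $-1$. Thus $\varrho$, of degree $2g-2$, has minimal degree in our extension. In the other extension, $(2^{g-2})\boxtimes\mathrm{std}$ has minimal degree.

By Howe [Ho, §4], a type of minimal degree occurs in the joint harmonics, and these generate the maximal isotypic quotient of the Weil representation. So the other extension first occurs in genus at least $g-1$. By conservation, ours occurs in genus $g$. The same result of Howe shows that the global lift is non-zero on the joint harmonics of $\varrho$. ∎

**Lemma 5.2.** *Let $y'\ge y$ have eigenvalues $\lambda_1\le\lambda_2\le\dots\le\lambda_g$. In the invariant metric at $y'$,*
$$\sum_T|q^T|\,\|\eta_T(y')\|\le M(\tau,x)\,(1+\lambda_2)^{-1/2},$$
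*where $M$ has polynomial growth. For $y'=\operatorname{diag}(y_1',y_2',y_3')$ with blocks of sizes $1,1,g-2$, the component along $d\log y_1'\wedge d\log y_2'$ is bounded by $M(1+y_1')^{-1/2}(1+y_2')^{-1/2}$. Both bounds hold with absolute values inside the defining sums and integrals.*

*Proof.* Diagonalize $y'$ by $\mathrm O(g)$. Three quarters of the Gaussian, together with $|q^T|$, give a positive definite majorant in $v$. This and the decay of $\alpha$ absorb all factors that are polynomial in $v$ or in the height of a ball.

The tuple $v$ comes from an independent rational tuple, so its condition number is polynomially bounded. Wherever some of the $s_i$ are below a suitable inverse polynomial, they form a submersion with inverse polynomial Jacobian. Its fibres have bounded volume in a unit ball. The coarea formula bounds the integral of the remaining Gaussian by a polynomial times $\prod_i(1+\lambda_i)^{-1}$.

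Each factor $\xi_l$ or $\bar\xi_l$ contributes $\lambda_l^{1/2}$, and the factor $s_{j'}$ is absorbed by the Gaussian. So the term containing $\xi^{(ij)}$ is $\ll(1+\lambda_i)^{-1/2}(1+\lambda_j)^{-1/2}$. ∎

**§5.2 Descent along the building.** We now integrate $\eta$ towards the cusps, as is done for Green forms in [GS].

**Proposition 5.3.** *There are a $P$-invariant form $u$, a $Q$-invariant form $u'$, and a $(P\cap Q)$-invariant function $w$, all continuous and of polynomial growth, such that*
$$\bar\partial u=\bar\partial u'=\eta,\qquad\bar\partial w=u-u' .$$
*The function $\oint w$ is holomorphic. At block diagonal $\tau=\operatorname{diag}(\tau_1,\tau_2,\tau_3)$, only indices $m_0>0$ occur in its Fourier expansion in $\tau_3$. There is a constant $c_0\ne0$ such that the $m_0$-th coefficient is $c_0R^{m_0}|(1-S_1)(1-S_2)$, multiplied by the theta functions of $m_0$.*

*Proof.* The equation $\bar\partial\eta=0$ says that each $\eta_T$ is closed. Let $b(\tau,t)\ge0$ be a family of matrices. Replacing $y$ by $y+b$ in $\eta_T$, but not in $q^T$, gives a form that is closed for $\bar\partial+d_t$.

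Suppose that $b$ is supported on a rational subspace $I\subset L_0$. Then this operation translates by $ib$ and multiplies the $m$-th Fourier mode along $I$ by $e^{2\pi\operatorname{tr}mb}$. So it commutes with the stabilizer of $I$.

Let $y^*$ be the Schur complement of $y_{11}$, placed in the lower right block. It is $Q$-equivariant. Define $u$ and $u'$ by integration over the rays $b=ty$ and $b=ty^*$. Define $w$ by integration over the cone $b=t_1y^*+t_2y$, suitably oriented. By Lemma 5.2, its integrand is $\ll(1+t_2)^{-1}(1+t_1+t_2)^{-3/2}$. So all three integrals converge, and Stokes' theorem gives the stated equations as distributions. It follows that $\bar\partial\oint w=0$.

For block diagonal $\tau$, apply Stokes' theorem to the pyramid
$$b=\operatorname{diag}(b_1y_1,\,b_2y_2,\,b_3y_3),\qquad0\le b_1,b_2\le b_3\le t .$$
As $t\to\infty$, the faces $b_2=b_3$ and $b_1=b_3$ give $w-w|\iota$. The integral over the face $b_1=0$ is $S_1$-invariant, and the integral over $b_2=0$ is $S_2$-invariant. So, up to sign, $\oint w$ is obtained by applying $(1-S_1)(1-S_2)$ to the limit of the integrals over $b_3=t$.

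On this face, put $\epsilon_i=e^{-2\pi y_i(1+b_i)|s_i|^2}$. The integrand is a constant multiple of
$$(\epsilon_1\bar\partial\epsilon_2-\epsilon_2\bar\partial\epsilon_1)\,\frac{db_1\,db_2}{(1+b_1)(1+b_2)},$$
multiplied by the Gaussian Thom form in $s_3,\dots,s_g$. The latter tends to a multiple of the current of integration over $s_3=\dots=s_g=0$. This locus is empty unless $m_0>0$.

By Lemma 5.2 we may pass to the limit. The result is (4.1), with $\mathcal G$ in place of $\mathcal G^+$, times the theta functions of $m_0$. Finally, all terms that contain $\mathcal G^\flat$ are killed by $(1-S_1)(1-S_2)$. ∎

**§5.3 Proof of the Theorem.** Choose $\varphi$ and $\alpha$ with $\eta\ne0$. By Proposition 4.2 and Theorem 2.1, we may replace $C$ by a convergent cocycle $C'$ modulo $R$. Put $w'=w-c_0C'$. Then $\bar\partial w'=u-u'$ still holds.

By Proposition 5.3 and Lemma 1.2, the holomorphic function $\oint w'$ vanishes on $\mathbb H_1\times\mathbb H_1\times\mathbb H_{g-2}$. This holds for every $x\in\mathbb G$, since §4.4 applies to every translate of $\varphi$.

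Fix $\tau_3$ and $x$, and restrict to $\mathbb H_2\times\mathrm{Mp}_4(\mathbb A_f)x$. Theorem 3.3 shows that $\oint w'$ vanishes on $\mathbb H_2\times\mathbb H_{g-2}$. The rational translations in the remaining off-diagonal block fix the octagon $a_0$. So $\oint w'$ vanishes whenever that block is rational, and hence identically.

By §1.3, the sum of $w'$ along a path now depends only on its endpoints. For $\gamma\in\Gamma$, let $w_\gamma$ be the sum from $L_0$ to $\gamma^{-1}L_0$. Then $\bar\partial w_\gamma=u|\gamma-u$.

Restrict $x$ to $\mathbb K$. Choose a smooth function $\chi$, supported in a Siegel set and with derivatives of polynomial growth, such that $\sum_{\gamma\in\Gamma}\chi\circ\gamma=1$. Put
$$\beta=u+\bar\partial\sum_\gamma(\chi\circ\gamma)\,w_\gamma=\sum_\gamma(\chi\circ\gamma)\,u|\gamma+\sum_\gamma w_\gamma\,\bar\partial(\chi\circ\gamma).$$
This form is continuous and $\Gamma$-invariant, and $\bar\partial\beta=\eta$.

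We claim that $\beta$ has polynomial growth on a Siegel set. Only finitely many $\gamma$ contribute there. For each of them, let $r$ be minimal such that $\gamma$ preserves $\langle e_{r+1},\dots,e_g\rangle$. By reduction theory, the first $r$ rows of $y$ are bounded on the support of $\chi\circ\gamma$ in the Siegel set.

Choose the path for $w_\gamma$ among the subspaces that contain $e_{r+1},\dots,e_g$. Then $C'$ is evaluated only at points whose imaginary part is bounded below, so its contribution is bounded. The contributions of $u$ and $w$ are polynomial. This proves the claim.

Since $\eta$ is rapidly decreasing, we obtain
$$\langle\eta,\eta\rangle=\langle\bar\partial\beta,\eta\rangle=\langle\beta,\bar\partial^*\eta\rangle=0 .$$
This contradicts Proposition 5.1, and the Theorem follows. It says that $H^{n+1}_{\mathcal M}(X,\mathbb Q(g))\otimes\mathbb C\to\mathcal H^\vee$ is surjective, which gives the Corollary. ∎

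## 6 | Open Questions

**§6.1 Small dimensions.** The hypothesis $n\ge9$ enters only through the splitting in Lemma 4.1. Section 2 needs $n\ge7$. We do not treat $n=5$ or $n=7$.

**§6.2 The special value.** Our proof gives no formula for $\xi$. Section 5 suggests that the numbers $r_\alpha(\xi)$ are periods of the class of $\eta$ in the coherent cohomology of the Siegel modular variety. Beilinson's formula would then become a relation between these periods and the Petersson norm of $\eta$, which involves $L(\frac32,\pi)$.

**§6.3 Other fields and weights.** Over a totally real field one needs a replacement for the theta block in Lemma 2.2. For symbols of three or more Borcherds products, the relations among octagons intervene, and our argument does not apply as it stands.
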